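\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{ass}[defn]{Hypothesis}
\newtheorem{ques}[defn]{Question}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\theenumi)}

\newcommand{\lm}{\longrightarrow}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\Bt}{\tilde{B}}
\newcommand{\Et}{\tilde{E}}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\done}{\hfill$\square$\vspace{2mm}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\Tr}{Tr}
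\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\begin{center}
\LARGE \textbf{Ruled orders and the lifting of Artin's conjecture from finite fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that Artin's conjectural birational classification of non-commutative projective surfaces lifts from finite fields to $\CC$, for surfaces with good reduction. Suppose that a Zariski dense set of fibres of a flat family of graded algebras are noetherian PI domains of GK dimension three with Hilbert polynomials. We show that the function field of the generic fibre is finite over its centre, is a skew polynomial extension of the function field of a curve, or is the function field of a Sklyanin algebra. No smoothness or normality is assumed. The proof shows that, once the Hilbert function is fixed, orders of large degree are ruled and their rulings are defined in bounded degree.
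\end{abstract}

Base fields are algebraically closed, and may have positive characteristic.

\section{Introduction} \label{sintro}

By a {\em non-commutative surface} we mean a noetherian connected graded domain $B$ of Gelfand-Kirillov dimension three. Its {\em function field} $D(B)$ is the degree zero part of its graded quotient ring. Artin conjectured [A97] (see also [SV, \S10]) that $D(B)$ is always one of the following:
\begin{enumerate}
\item a division ring finite dimensional over its centre;
\item the quotient ring $L(t;\s)$ or $L(t;\delta)$ of an Ore extension of the function field $L$ of a curve;
\item the function field of a three-dimensional Sklyanin algebra.
\end{enumerate}
We call this {\em Artin's list}. The analogous problem for curves was solved in [AS].

Much of the work on orders over surfaces was undertaken with this conjecture in mind. Orders have a minimal model program [CI] and a birational classification [CK05]. Chan and Chan [CC] showed that ruled orders are swept out by rational curves, and so give examples of the Mori contractions which were introduced in [CN] as a step towards the conjecture. In the other direction, Rains [Rains] showed that the known non-commutative ruled surfaces specialise to maximal orders, and used reduction modulo $p$ to study them. These results describe orders and the known surfaces. They do not say whether an unknown surface could be a limit of orders.

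Over $\Fp$, the division rings in ii) and iii) are finite over their centres. The conjecture then says simply that $D(B)$ is finite over the function field of a commutative surface. A statement of this kind is proved in [Bell] for filtered deformations of two-dimensional commutative domains. The next question was one of the main topics of the 2019 AIM workshop on the conjecture [AIM].

\begin{ques} \label{qlift}
Does Artin's conjecture over $\Fp$ imply Artin's conjecture in characteristic zero?
\end{ques}

The difficulty is that the reductions of a surface which is not finite over its centre have degree tending to infinity. Their centres do not lift, and any structure found on them is given by equations whose degrees might grow with $p$. They may also be singular, non-normal and wildly ramified. We are thus led to a question purely about orders.

\begin{ques} \label{qlarge}
What do orders of very large degree with a fixed Hilbert function look like?
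\end{ques}

We need two definitions. A graded algebra {\em has Hilbert polynomials of period $r$} if, for each finitely generated graded left or right module $M$, the function $\dim M_n$ is eventually polynomial on each residue class modulo $r$. If $r=1$ we omit the period. For example, any quotient of a noetherian algebra of finite global dimension with Hilbert series $\prod (1-t^{r_j})^{-1}$ has Hilbert polynomials of period $\prod r_j$. A {\em flat family} over a commutative domain $R$ is a graded $R$-algebra $\BB$ with $\BB_0 = R$ and each $\BB_n$ finitely generated projective. Its {\em fibre} at a prime of $R$ is its base change to an algebraic closure of the residue field. Our main theorem is the following.

\begin{thm} \label{tmain}
Let $\BB$ be a flat family over a countable subring $R$ of $\CC$, and fix $r$. Suppose that the fibres at a Zariski dense set of primes are non-commutative surfaces which satisfy a polynomial identity and have Hilbert polynomials of period $r$. Then $\BB \otimes_R \CC$ is a domain whose function field is on Artin's list.
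\end{thm}

The residue fields may have any characteristic. So the theorem covers specialisation of parameters to roots of unity as well as reduction modulo $p$. It gives a positive answer to question~\ref{qlift} for surfaces with good reduction.

\begin{thm} \label{tlift}
Let $\BB$ be a flat family over a finitely generated subring $R$ of $\CC$, and fix $r$. Suppose that the fibres at a Zariski dense set of closed points are non-commutative surfaces with Hilbert polynomials of period $r$. If these fibres satisfy Artin's conjecture, that is, their function fields are finite over function fields of commutative surfaces, then the function field of $\BB \otimes_R \CC$ is on Artin's list.
\end{thm}

We do not prove the conjecture over $\Fp$, nor that every complex surface has good reduction in this sense. The theorem shows that these two problems are all that remains of the conjecture over $\CC$.

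The answer to question~\ref{qlarge} is that such orders are ruled.

\begin{thm} \label{torders}
Given a Hilbert function and a period $r$, there is a number $N_0$ with the following property. Let $B$ be a PI non-commutative surface with this Hilbert function and with Hilbert polynomials of period $r$, over a field of characteristic zero or greater than $N_0$. Suppose that $D(B)$ has degree $N > N_0$. Then the centre of $D(B)$ has a smooth projective model $Z$, with a $\PP^1$-fibration, on which $D(B)$ ramifies exactly along the support of an effective divisor $C \equiv -K_Z$. All the ramification indices equal $N$, and the maximal orders have canonical class $K_Z/N$.
\end{thm}

In characteristic zero $C$ is reduced, so the ramification is a bisection together with components of fibres, as in [CC]. Anticanonical divisors are expected here from the Poisson structures attached to first order deformations [A97], [Ing]. Our argument uses no deformation theory, which is why singular fibres can be allowed. It does rely on two ideas of Artin and de Jong [AdJ] that also appear in [CC]: the use of Tsen's theorem on the generic fibre of a ruling, and the use of the reduced norm to bound spaces of sections.

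Section~\ref{ssetup} attaches a polarised order to a PI surface and sets up the passage to the limit. Section~\ref{slocal} computes the discriminant at a wildly ramified curve, and section~\ref{sineq} proves two global inequalities. In sections~\ref{sbounded} and \ref{santi} we show that the centre is bounded and the ramification is anticanonical. To see the ruling in bounded degree we need an upper bound on the second Chern class, which is obtained in section~\ref{schern}. Section~\ref{sheight} identifies the function field of the limit with the elements of bounded height, and section~\ref{sgeneric} computes it from the generic fibre of the ruling. The three theorems are deduced in section~\ref{sfinal}.

\section{Background and Setup} \label{ssetup}

Let $B$ be a PI non-commutative surface over $k$ with Hilbert polynomials and with $B_1 \neq 0$. Fix a non-zero $z \in B_1$ and write
$$\dim B_n = \tfrac{1}{2}dn^2 + d_1 n + d_0 \quad \text{for } n \gg 0.$$
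Let $Q$ be the graded quotient ring, $D = Q_0$, and $N$ the degree of $D$. A finitely generated graded module $M$ of GK dimension at most two has Hilbert polynomial $e(M)n + \text{const}$, where $e(M)$ is a non-negative integer.

By the theory of trace rings [MR, \S13.9], $B$ lies in a graded maximal order $\Bt \subset Q$ which is finite over its finitely generated centre, and $B$ contains a non-zero graded ideal of $\Bt$. As $B$ is noetherian, $\Bt$ is a finite $B$-module on either side. Hence $\Bt$ has Hilbert polynomials, and $T := \Bt/B$ has GK dimension at most two. Let $X$ be the Proj of the centre of $\Bt$. Let $\call_n \subset Q_n$ be the sheaf on $X$ defined by $\Bt(n)$, and put $A_0 = \call_0$.

\begin{lemma} \label{lprincipal}
Locally on $X$, there is $a \in Q_1$ with $\call_n = A_0a^n = a^nA_0$ for all $n$.
\end{lemma}
\pf Work at a closed point of $X$, where the graded ring $\bigoplus \call_n$ has a central unit of positive degree. If $M$ is a graded simple module over this ring, then $\dim M_n$ is periodic and $M_{\geq 0}$ is finite over $\Bt$. So $\dim M_n$ is constant. Each simple $A_0$-module $U$ is the degree zero part of such an $M$, and $M$ is generated by each of its components. Thus $\call_{\pm 1}\call_{\mp 1}U = U$ for all $U$, and the ring is strongly graded. Moreover $\dim \Hom(\call_1,U) = \dim M_{-1} = \dim U$, so the projective module $\call_1$ is free of rank one. \done

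Since $\Bt$ is maximal, $A_0$ is reflexive. At a codimension one point of $X$ it is hereditary, and conjugation by $a$ permutes its maximal ideals transitively, so its blocks have equal size. The centre of $A_0$ defines a normal projective surface $Z_0$, finite over $X$, whose function field is the centre of $D$. Conjugation by $a$ induces an automorphism $\tau$ of $Z_0$ of finite order.

For non-zero $b \in \Bt_n$, let $\dv(b)$ be the effective Cartier divisor on $Z_0$ with local equation $\Nrd(ba^{-n})$. Put $H = \dv(z)$. Then $\dv(b)$ is linearly equivalent to $\dv(z^n) = H + \tau H + \cdots + \tau^{n-1}H$. For $m$ sufficiently divisible we have $\call_m = A_0 \otimes \calo(m)$, with $\calo(m)$ an ample line bundle pulled back from $X$.

For an order $A$ of degree $N$, let $A^{\vee}$ be its dual under the reduced trace. Define $\Delta(A)$ by requiring that $A^{\vee}/A$ have cycle $N^2\Delta(A)$. Thus $c_1(A) = -\frac{1}{2}N^2\Delta(A)$, and the canonical class of $A$ is $K + \Delta(A)$.

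\begin{prop} \label{pH}
The divisor $H$ is ample, $\tau H \equiv H$, $H^2 = d$ and
$$-N\,(K_{Z_0} + \Delta(A_0)) \cdot H = 2d_1 + 2e(T).$$
\end{prop}
\pf Let $E \subset Z_0$ be a curve with ideal $I$. Right multiplication by $u$ has determinant $\Nrd(u)^N$, so
$$\chi(\call_n/I\call_n) = \chi(A_0/IA_0) + N\dv(z^n) \cdot E.$$
For $n \gg 0$ this is the Hilbert function of a finite right $\Bt$-module. Its increments $N\tau^nH \cdot E$ are periodic, hence constant. So $\tau H \equiv H$ and $\calo(m) \equiv mH/N$. Now apply Riemann-Roch to $A_0 \otimes \calo(m)$, and compare with $\dim \Bt_m = \dim B_m + \dim T_m$. \done

We pass to the limit using a non-principal ultrafilter on $\mathbb{N}$. All objects depend on an index $i \in \mathbb{N}$, which we suppress, and assertions about them hold for all $i$ in some member of the ultrafilter. A real number depending on $i$ is {\em bounded} if its absolute value is at most some constant, and {\em infinite} otherwise. It is {\em infinitesimal} if its absolute value is less than each positive constant. The letter $c$ denotes a bounded positive number which may change from line to line.

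\begin{ass} \label{aseq}
The $B = B^{[i]}$ are PI surfaces as above, over fields $k = k^{[i]}$, all with the same Hilbert function. The characteristic $p$ is zero or infinite, and $N$ is infinite.
\end{ass}
This is in force in sections~\ref{sbounded} to \ref{sgeneric}. Let $k^{\sharp}$ be the ultraproduct of the $k^{[i]}$, and let $B^{\sharp}$ be the degreewise ultraproduct of the $B^{[i]}$. It is a graded domain over $k^{\sharp}$ with the same Hilbert function, so it has a graded quotient ring. Its function field $D^{\sharp}$ is the subring of the ultraproduct of the $D^{[i]}$ consisting of the fractions $bb'^{-1}$ with $b,b' \in B_n$ and $n$ bounded. Our task is to compute $D^{\sharp}$.

\section{Local behaviour} \label{slocal}

Let $\calk = \kappa((t))$ be the completed function field of a surface along a curve, with valuation $v$. Let $\alpha \in \Br \calk$ be represented by a division algebra $D_{\alpha}$ of degree $n$, with valuation ring $\Lambda$ and radical $J$. By Tsen's theorem $\Lambda/J$ is a field, and it is a simple extension of $\kappa$ because $\kappa$ is the function field of a curve. So the residue degree and ramification index are both at most $n$. Their product is $n^2$ [Rei, \S13], so both equal $n$.

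Write $\Lambda^{\vee} = J^{-j}$ and put $\delta(\alpha) = j/n$. This is the coefficient of the curve in $\Delta(A)$ for any maximal order $A$ in the class $\alpha$. Since $\trd J^l$ is generated by $t^{\lfloor (l+j)/n \rfloor}$, we have
$$\lambda(\alpha) := \min_{a \neq 0}\ (v(\trd a) - v(a)) = \delta(\alpha) - 1 + 1/n \geq 0 .$$
Consider more generally a hereditary order with $\ell$ equal blocks in a matrix algebra over $D_{\alpha}$. The element $t$ generates the $\ell n$-th power of its radical, and its discriminant has coefficient
\begin{equation} \label{ehered}
\lambda(\alpha) + 1 - 1/\ell n .
\end{equation}
A finite unramified extension of $\calk$ takes such an order to another one, without changing $\ell n$ or the discriminant. Hence $\lambda(\alpha)$ is invariant under these extensions.

In characteristic $p>0$, let $[a,b)$ be the cyclic algebra generated by $y,u$ with $y^p - y = a$, $u^p = b$ and $uyu^{-1} = y+1$.

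\begin{defn}
We say $\alpha$ has {\em level} $0$ if it is split by an unramified extension. For $0<w<p$, we say it has {\em level} $w$ if over some finite unramified extension it becomes $[a,x)$, where $v(a) = -w$ and $x$ is a separating element of the coefficient field.
\end{defn}
If $w>0$ then $p$ divides $n$. Multiplying $\alpha$ by an integer prime to $p$ preserves the level. A class of level $0$ has index equal to its order, since $\Br \kappa = 0$. In characteristic zero every class has level $0$, and we read $w/p$ as $0$.

\begin{prop} \label{plevel}
\begin{enumerate}
\item If $\alpha$ has level $w$ then $\delta(\alpha) = 1 + w - (1/n + w/p)$.
\item If $\delta(\alpha) < p/2$ then $\alpha$ has a level.
\end{enumerate}
\end{prop}
\pf For i) we must show $\lambda = (1-1/p)w$, so we may make an unramified extension. The case $w=0$ is then clear. If $\alpha = [a,x)$ with $w>0$, then $\calk(y)$ is totally ramified with different exponent $(p-1)(w+1)$. The order $\bigoplus_l \calo_{\calk(y)}u^l$ is the valuation ring, since modulo a uniformiser of $\calk(y)$ it is the field $\kappa(x^{1/p})$. Thus $j = (p-1)(w+1)$, as required.

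For ii) we use the following results of Kato [Kato, proposition~6.3, proposition~6.1, theorem~3.2]. The subgroup $\mathrm{fil}_m \subset \Br \calk$ consists of the classes whose cup product with $1 + t^{m+1}\calo_{\calk'}$ vanishes for every henselian extension $\calk'/\calk$ with uniformiser $t$. Classes in $\mathrm{fil}_0$ are split by unramified extensions. The $p$-torsion of $\mathrm{fil}_m$ is generated by the $[a,b)$ with $v(a) \geq -m$.

Let $m > 2\lambda$ be an integer. Choose $a \in D_{\alpha}$ with $v(\trd a) = m$ and $v(a) = m - \lambda > m/2$. Then $\Nrd(1+\theta a)$ is $1 + \theta \trd a$ plus terms in $\theta$ whose coefficients have valuation greater than $m$. By Hensel's lemma, every element of $1 + t^m\calo_{\calk'}$ is a reduced norm. Such elements have zero cup product with $\alpha$. We may take $m = p$, so $\alpha \in \mathrm{fil}_{p-1}$. Since $(1+t\theta)^p = 1 + t^p\theta^p$, it follows that $p\alpha \in \mathrm{fil}_0$.

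After an unramified extension, $\alpha$ is therefore a sum of classes $[a,b)$ with $v(a) > -p$. The assignment $a\,db/b \mapsto [a,b)$ defines an additive map on $\Omega^1_{\calk}$ which kills exact forms. So $\alpha$ is the image of a form $a\,dx/x + a'\,dt/t$ with $v(a),v(a')>-p$. For $0<l<p$ and $g \in \kappa$, the form $gt^{-l}dt/t$ is congruent to $l^{-1}t^{-l}dg$ modulo exact forms. We may thus assume $v(a') \geq 0$, and then a further unramified extension splits $[a',t)$. This leaves $[a,x)$, which has level $0$ if $v(a) \geq 0$ and level $-v(a)$ otherwise. \done

\section{Two inequalities} \label{sineq}

In this section $Z$ is any smooth projective surface, $K = K_Z$, and $A$ is a maximal order in a division algebra of degree $N$ over $k(Z)$. Write $\Delta = \Delta(A) = \sum \delta_E E$, and let $n_E$ be the index of the completion along $E$. These depend only on the Brauer class. The first inequality is the argument of Artin and de Jong given in [CC, proposition~3.1].

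\begin{lemma} \label{lfibre}
Let $f: Z \lm S$ be a $\PP^1$-fibration with fibre $F$, and let $\eta$ be the generic point of $S$. Then $H^0(A_{\eta})$ is a field of degree at most $N$ over $k(S)$, and $\Delta \cdot F \geq 2 - 2/N$. If equality holds, the degree is $N$ and $H^1(A_{\eta}) = 0$.
\end{lemma}
\pf The ring $H^0(A_{\eta})$ is a finite dimensional division algebra over $k(S)$, so it is a field. Its tensor product with $k(Z)$ over $k(S)$ is a subfield of the division algebra, so its degree is at most $N$. On the other hand $\chi(A_{\eta}) = N^2(1 - \frac{1}{2}\Delta \cdot F)$. \done

The second is an adjunction inequality, valid for any ramification. Let $\Et$ be the smooth curve whose function field is the residue field $\Lambda/J$ along $E$. It has degree $n_E$ over $E$.

\begin{lemma} \label{ladj}
If $E$ is an integral curve of geometric genus $g$, then
$$n_E(K+\Delta) \cdot E + E^2 \geq 2g - 2.$$
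In particular, if $E$ is the exceptional curve of the blowup of a point $x$, then
\begin{equation} \label{eblowup}
\delta_E \leq \mult_x \Delta - 1 + 1/n_E .
\end{equation}
\end{lemma}
\pf Put $n = n_E$ and $r = N/n$. Let $J^{(l)}$ be the reflexive ideal of $A$ given by the $l$-th power of the radical along $E$, so $J^{(n)} = A(-E)$. The sheaf $G_l = J^{(l)}/J^{(l+1)}$ is torsion-free on $E$. Generically it is $M_r(k(\Et))s^l$, where $s$ acts on $k(\Et)$ by an automorphism over $k(E)$. So $\hat{G}_l = \calo_{\Et}G_l$ is a vector bundle of rank $r^2$ on $\Et$.

As $\hat{G}_0$ is an order, its trace form shows that $\deg \hat{G}_0 \leq 0$. For $0<l<n$, the trace of the product gives a generically perfect semilinear pairing of $\hat{G}_l$ and $\hat{G}_{n-l}$ into $\calo_{\Et}(-E)$. Hence $\deg \hat{G}_l + \deg \hat{G}_{n-l} \leq -r^2nE^2$. Since $\Et$ has genus at least $g$, summing gives
$$-\tfrac{1}{2}N^2(K + E + \Delta) \cdot E = \chi(A|_E) \leq r^2n(1-g) - \tfrac{1}{2}r^2n(n-1)E^2 ,$$
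which rearranges to the stated inequality. \done

\section{Bounded models} \label{sbounded}

We now assume hypothesis~\ref{aseq}. A {\em model} is a smooth projective surface $Z$ with a birational morphism $\pi: Z \lm Z_0$. We write $H$ also for $\pi^*H$, and $\Delta$ for the discriminant of a maximal order in $D$ on $Z$. A curve is {\em exceptional} if $H \cdot E = 0$. Otherwise $H \cdot E \geq 1$, as $H$ is Cartier.

By the Hodge index theorem, $\|x\|^2 = 2(x \cdot H)^2/d - x^2$ is a positive definite form on numerical classes, and $|x \cdot y| \leq \|x\|\|y\|$. We say that $Z$ is {\em bounded} if its Picard number and $\|K\|$ are bounded. A blowup of a bounded model is bounded. A divisor is {\em bounded} if it is a combination, with bounded coefficients, of a bounded number of curves of bounded $H$-degree.

\begin{lemma} \label{lbounded}
Let $Z$ be a bounded model.
\begin{enumerate}
\item Every integral curve satisfies $\|E\| \leq c(1 + H \cdot E)$. So bounded divisors have bounded intersection numbers with each other and with $K$.
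\item Let $M$ be an effective $\mathbb{Q}$-divisor with non-zero coefficients at least $1/2$. If $M \cdot H \leq c$, and $M \cdot E \geq -c$ for all exceptional $E$, then $M$ is bounded. This applies to $\dv(b)$ when $b$ has bounded degree.
\item There is a bounded ample divisor $\Theta$ with $\Theta - H$ nef. If $P$ is bounded then $P + j\Theta$ is ample for some bounded $j$.
\end{enumerate}
\end{lemma}
\pf The inequality $E^2 \geq -2 - K \cdot E$ gives $\|E\|^2 \leq 2(H \cdot E)^2/d + 2 + \|K\|\|E\|$, which proves i). It follows that the intersection matrix of the exceptional curves is one of finitely many negative definite matrices.

In ii), the non-exceptional part of $M$ is clearly bounded. Let $M_1$ be the exceptional part and $\mu$ the sum of its coefficients. Then $M_1^2 \geq -c\mu$ by hypothesis and i), whilst $M_1^2 \leq -\mu^2/c$. So $\mu$ is bounded.

For iii), choose a bounded exceptional divisor $W$ with $W \cdot E < 0$ for all exceptional $E$. By i) and Nakai's criterion, $\Theta = jH - W$ works for a large bounded $j$. The last claim follows from i) in the same way. \done

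\begin{prop} \label{pminres}
The minimal resolution $Z$ of $Z_0$ is a bounded model, and $\Delta$ is bounded on it. Either $K \equiv 0$ or $Z$ is birationally ruled.
\end{prop}
\pf Proposition~\ref{pH} gives
\begin{equation} \label{ebasic}
(K_{Z_0} + \Delta(A_0)) \cdot H \leq -2d_1/N,
\end{equation}
and the right hand side is infinitesimal. So the integer $K \cdot H$ is at most $0$. On the minimal resolution, $K \cdot E \geq 0$ for exceptional $E$. Hence $K + 3H$ is nef by the cone theorem. This gives $K \cdot H \geq -3d$ and $K^2 \geq -9d$, so $\|K\|$ is bounded.

If a multiple of $K$ is effective, then it is exceptional and has non-negative square, so it is zero. By the classification of surfaces, either $K \equiv 0$ and the Picard number is at most $22$, or $Z$ is birationally ruled. In the second case the lower bound on $K^2$ bounds both the Picard number and the genus of the base.

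By (\ref{ehered}) and (\ref{ebasic}), $\Delta \cdot H$ is bounded. For exceptional $E$, lemma~\ref{ladj} gives $\Delta \cdot E \geq -K \cdot E - 1$. So lemma~\ref{lbounded}ii) applies to $\Delta$. \done

\section{The ramification is anticanonical} \label{santi}

Let $Z$ be a bounded model on which $\Delta$ is bounded. By (\ref{eblowup}), these conditions survive a blowup. By proposition~\ref{plevel}, the class $\alpha$ of $D$ has a bounded level $w_E$ along each curve $E$. Put $c_E = 1 + w_E$ and
$$C = \sum_{n_E \text{ infinite}} c_E E .$$
For each component $E$ of $C$, the difference $\eps_E := c_E - \delta_E = 1/n_E + w_E/p$ is a positive infinitesimal.

\begin{prop} \label{pnef}
After successively contracting $(-1)$-curves disjoint from $C$, the divisor $K+C$ becomes nef.
\end{prop}
\pf Let $M$ be the product of the bounded indices $n_E$, and put $\beta = M\alpha$. Then $\beta$ is unramified away from $C$. Along the components of $C$ it has the same levels as $\alpha$. It also has infinite index there, since otherwise $\alpha$ would have bounded order locally, hence level $0$ and bounded index. So its discriminant $\Delta(\beta) \leq C$ differs from $C$ by infinitesimals. The index of $\beta$ over $k(Z)$ is infinite too. Otherwise $\alpha$ would have bounded order, prime to $p$, and $N$ would equal this order by de Jong's theorem [dJ].

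Contract $(-1)$-curves disjoint from $C$ until none remain. For a component $E$ of $C$, lemma~\ref{ladj} applied to $\beta$ bounds the integer $(K+C) \cdot E$ below by an infinitesimal. So this integer is non-negative. Any other curve with $E^2<0$ and $(K+C) \cdot E<0$ would be a $(-1)$-curve disjoint from $C$.

Suppose $K+C$ is negative on an extremal ray of the closed cone of curves. The ray is not spanned by a curve of negative square, so it is nef, and therefore $K$-negative. Thus the surface is either a $\PP^1$-bundle with $C \cdot F \leq 1$, or $\PP^2$ with $\deg C \leq 2$. The first case contradicts lemma~\ref{lfibre} for $\beta$. In the second, blow up a point $x$ of $C$ (any point if $C=0$), and let $E$ be the exceptional curve and $F$ the fibre of the resulting ruling. Then
$$\Delta(\beta) \cdot F = \deg \Delta(\beta) - \mult_x \Delta(\beta) + \delta_E(\beta).$$
This is at most $1$ if $\beta$ is unramified along $E$, and at most $3/2$ otherwise by (\ref{eblowup}). Again lemma~\ref{lfibre} is contradicted. \done

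We call $Z$ {\em crepant} if $K + C \equiv 0$ and $\Delta$ is supported on $C$.

\begin{prop} \label{pcrepant}
\begin{enumerate}
\item The minimal resolution is crepant. Its exceptional curves outside $C$ are $(-2)$-curves disjoint from $C$. The order $A_0$ is Azumaya at the generic point of each curve of $Z_0$ outside $C$.
\item The blowup of a crepant model at a point of multiplicity $\mu \geq 1$ on $C$ is crepant, and the new curve has coefficient $\mu - 1$ in $C$.
\end{enumerate}
\end{prop}
\pf For i), proposition~\ref{pnef} writes $K+C$ as the sum of a nef divisor and an effective divisor. If any curve was contracted, the effective divisor contains a $(-1)$-curve, which is not exceptional. By (\ref{ehered}), any curve outside $C$ along which $A_0$ is not Azumaya has coefficient at least $1/2$ in $\Delta(A_0)$. So (\ref{ebasic}) shows that there is no such curve, that nothing was contracted, and that $(K+C) \cdot H = 0$. A nef divisor orthogonal to $H$ is numerically trivial.

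An exceptional curve $E$ outside $C$ now has $0 \leq K \cdot E = -C \cdot E$, so it is a $(-2)$-curve disjoint from $C$. Let $\Delta'$ be the part of $\Delta$ supported on such curves. Lemma~\ref{ladj} gives $\Delta' \cdot E \geq 0$ for each of them, so $\Delta' = 0$.

For ii), let $\gamma$ be the coefficient in $C$ of the new curve $E$. Then $K + C \equiv (\gamma - \mu + 1)E$ is pseudo-effective by proposition~\ref{pnef}, so $\gamma \geq \mu - 1$. By (\ref{eblowup}), $\delta_E < \mu - 1 + 1/n_E$. If $n_E$ is infinite, this gives $\gamma \leq \mu - 1$. If $n_E$ is bounded then $\gamma = 0$ and $\mu = 1$, so $1 - 1/n_E \leq \delta_E < 1/n_E$ and $n_E = 1$. \done

\begin{prop} \label{pnonzero}
On the minimal resolution, $C \neq 0$.
\end{prop}
\pf Suppose $C = 0$. Then $K \equiv 0$, and $A_0$ extends from the smooth locus of $Z_0$ to an Azumaya algebra $A$ on $Z$. By Tsen's theorem, each effective divisor $G$ supports a coherent right $A$-module $M$ with cycle $NG$. Modules of finite length have length divisible by $N$. So $\phi(G) = \chi(M) \bmod N$ depends only on $G$, and $\phi$ extends to a homomorphism on divisors.

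If $G$ moves in a family over a curve, then after a finite base change we may choose $M$ on the generic member and extend it to a flat family. So $\phi$ is constant in families and factors through the N\'eron-Severi group.

For $G$ in the smooth locus of $Z_0$, the module $M \otimes \call_1$ has Euler characteristic $\chi(M) + H \cdot G$. It is supported on $\tau'G$, where $\tau'$ is $\tau$ or $\tau^{-1}$ according to convention. As $H$ is linearly equivalent to a difference of such divisors, $\phi(\tau'H - H) = d$. But $\tau'H - H$ is a torsion class, and the torsion in the N\'eron-Severi group of a surface with $K \equiv 0$ has bounded order. So $N$ divides a bounded positive integer, which is absurd. \done

We now fix a model $Z$. Start with the minimal resolution and blow up singular points of components of $C$ until all components are smooth. This takes a bounded number of steps, as their arithmetic genera are bounded. If the result is $\PP^2$ and $C$ is not a smooth cubic, blow up a point of multiplicity at least two on $C$. Each new curve lies in $C$. So each connected component of the exceptional locus either lies in $C$, or is a du Val configuration disjoint from $C$.

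Put $Z^+ = Z$, unless $Z = \PP^2$ and $C$ is a smooth cubic. In that case let $Z^+$ be the blowup at a general point of $C$. Both $Z$ and $Z^+$ are crepant.

\begin{thm} \label{tanti}
There is a $\PP^1$-fibration $f: Z^+ \lm S$ whose fibre $F$ is bounded. Every component $E$ of $C$ has $n_E = N$, and $\Delta = (1-1/N)C$.
\end{thm}
\pf Take $\Theta$ as in lemma~\ref{lbounded} on $Z^+$. Since $K \cdot \Theta = -C \cdot \Theta \leq -1$, the divisor $K + \Theta/(2\Theta^2)$ is not nef. By the cone theorem it is negative on an extremal curve $E$ with $-K \cdot E \leq 3$, so $\Theta \cdot E \leq 6\Theta^2$. If $E$ is a $(-1)$-curve, contract it. The image of $\Theta$ is ample with bounded square, and $-K$ is still numerically a non-zero effective divisor, so we can repeat. After a bounded number of steps we reach a $\PP^1$-bundle with fibres of bounded degree, or $\PP^2$ with lines of bounded degree. In the latter case we use the lines through the image of the last contracted curve. This gives $f$.

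For a component $E$ of $C$ we have $n_E \leq N$, and $p \leq N$ if $w_E>0$. So $\eps_E \geq c_E/N$, and equality forces $n_E = N$. As $C \cdot F = 2$, lemma~\ref{lfibre} reads
$$\sum \eps_E\, E \cdot F \leq 2/N = \sum (c_E/N)\, E \cdot F.$$
Hence equality holds for the horizontal components. Suppose it holds for some $E$. Since $E$ is smooth, $2g-2 = (E - C) \cdot E$, and lemma~\ref{ladj} becomes
$$\sum_{E' \neq E} (N\eps_{E'} - c_{E'})\, E' \cdot E \leq 0 .$$
So equality holds for each $E'$ meeting $E$. Finally, each connected component $C'$ of $C$ contains a horizontal curve. Indeed $\chi(\calo_{C'}) = -\frac{1}{2}(K+C') \cdot C' = 0$, whereas a non-zero effective divisor supported in a fibre has $H^1(\calo_{C'}) = 0$. \done

\section{Bounding the second Chern class} \label{schern}

For a maximal order, an upper bound on $c_2$ is the same as a lower bound on the Euler characteristic. We obtain one from the constant term $d_0$.

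By theorem~\ref{tanti}, $D$ remains a division ring when completed along a component $E$ of $C$. So it has a valuation $\nu_E: D^{\times} \lm \mathbb{Z}$ with residue field $k(\Et)$, and the valuation ring is the only hereditary order there. For a maximal order $A$ on $Z$ or $Z^+$ and a divisor $W = \sum W_EE$ supported on $C$, let $J_W$ be the reflexive sheaf which equals $A$ away from $C$ and is defined by $\nu_E \geq W_E$ along each $E$. Thus $J_{NW} = A(-W)$.

\begin{lemma} \label{lpieces}
For each component $E$ of $C$, the curves $E$ and $\Et$ have the same genus, and $J_W/J_{W+E}$ is a line bundle on $\Et$ of degree $-W \cdot E$.
\end{lemma}
\pf Let $G = J_W/J_{W+E}$. It generates a line bundle $\hat{G}$ on $\Et$. Multiplication maps the $N$-th power of $\hat{G}$ into $\calo_{\Et}(-W)$, so $\deg \hat{G} \leq -W \cdot E$. Therefore $\chi(G) \leq \chi(\calo_E) - W \cdot E$, and equality implies the lemma. Summing this inequality over $W + lE$ for $0 \leq l < N$ gives
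$$\chi(J_W|_E) \leq N\chi(\calo_E) - NW \cdot E - \tfrac{1}{2}N(N-1)E^2 .$$
But $c_1(J_W) \equiv \frac{1}{2}N(N-1)K - NW$ by theorem~\ref{tanti}, so Riemann-Roch on $E$ shows that the two sides are equal. \done

\begin{prop} \label{pextend}
There is a maximal order $A$ on $Z$ with $\pi_*A = A_0$, such that $R^1\pi_*J_W$ has bounded length for every bounded $W$ supported on $C$.
\end{prop}
\pf The order $A_0$ is maximal in codimension one, so we need only choose $A$ along the exceptional curves. Along those in $C$ we take the valuation ring. It contains the local sections of $A_0$, as they are integral.

Consider a du Val point, and pass to its complete local ring. The class $\alpha$ is unramified on the resolution. It is trivial there, because it splits compatibly on the infinitesimal neighbourhoods of the exceptional curve. So $A_0 = \End M$ for a reflexive module $M$. By [AVe, lemma~1.1], the sheaf $\tilde{M} = \pi^*M/\text{torsion}$ is locally free and $R^1\pi_*\tilde{M}^{\vee} = 0$. It is globally generated, so its endomorphism sheaf also has vanishing $R^1\pi_*$. We use this endomorphism sheaf to define $A$ along these curves. It contains $A_0$, and $A_0$ is reflexive, so $\pi_*A = A_0$.

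Now consider a connected component of the exceptional locus which lies in $C$. Choose a bounded effective divisor $W'$ on it with $W' \cdot E<0$ for each of its curves. The corresponding part of $R^1\pi_*J_W$ is $\varprojlim_j H^1(J_W/J_{W+jW'})$. By lemma~\ref{lpieces}, $J_{W+jW'}/J_{W+(j+1)W'}$ is filtered by a bounded number of line bundles, on curves of bounded genus, with degrees between $j-c$ and $cj+c$. So the limit is attained at a bounded $j$ and has bounded dimension. \done

The next lemma deals with the possibility that $B$ is not normal. For it and the following theorem, we replace $B$ and $\Bt$ by Veronese subalgebras of bounded index so that $\tau$ fixes each component of $C$ on $Z_0$. This does not change $A$. For such a component, $\nu_E$ extends to a graded valuation of $Q$ by $\nu_E(b) = \nu_E(ba^{-n})$, with $a$ as in lemma~\ref{lprincipal}. For $W$ supported on these components, let $I_W \subset \Bt$ be the ideal defined by the conditions $\nu_E \geq W_E$.

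\begin{lemma} \label{lconductor}
There is a bounded $W \geq 0$ such that $I_W/(I_W \cap B)$ has GK dimension at most one.
\end{lemma}
\pf Proposition~\ref{pH} and theorem~\ref{tanti} give $2e(T) = C \cdot H - 2d_1$, so $e(T)$ is bounded. We compute lengths of graded modules modulo those of GK dimension at most one. Multiplicities are integers, so the length of $M$ is at most $e(M)$.

A graded prime factor ring $R$ of GK dimension two has length equal to its graded Goldie rank $\rho(R)$. Let $M \neq 0$ be a graded $(R,R')$-bimodule which is finite and torsion-free on both sides. Localising $M$ on one side also localises it on the other. The idempotents of the graded quotient rings then show that $M$ has left length at least $\rho(R')$ and right length at least $\rho(R)$.

Filter the $B$-bimodule $T$ so that each factor is of this type or has GK dimension at most one. Let $\mathfrak{a}$ be the product of the left annihilators of the factors, ordered so that $\mathfrak{a}\Bt \subset B$. At most $e(T)$ of these annihilators are primes $\mathfrak{p}$ with $B/\mathfrak{p}$ of GK dimension two, and each has $\rho(B/\mathfrak{p}) \leq e(T)$. The others generate the unit ideal of $\Bt$ along every curve of $Z_0$.

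For such a prime, $\Bt/\mathfrak{p}\Bt$ is an extension of a quotient of $T$ by a quotient of $B/\mathfrak{p}$. So its left length is at most $2e(T)$. It cannot be supported along a curve outside $C$. For $A_0$ is Azumaya there, so the corresponding prime factor of $\Bt$ has Goldie rank at least $N$, and the left length would be at least $N$. Along a component $E$ of $C$, its left length is at least the minimum of $\nu_E$ on $\mathfrak{p}$, so this minimum is bounded. Hence $\mathfrak{a}\Bt$ agrees along every curve of $Z_0$ with $I_W$, for some bounded $W$. \done

\begin{thm} \label{tchi}
We have $\chi(A) \geq -c$. Moreover there is a maximal order on $Z^+$ which contains $A_0$ and satisfies the same bound.
\end{thm}
\pf Take $W$ from lemma~\ref{lconductor}. We compare constant terms of Hilbert polynomials, evaluating them at large and sufficiently divisible $n$. We have $(I_W)_n = H^0(Z, J_W \otimes \calo(n))$. So the constant term for $I_W$ is $\chi(J_W) + \len R^1\pi_*J_W$, and the one for $I_W \cap B$ is no larger.

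Pass from $0$ to $W$ by adding one curve $E$ at a time. This filters $A/J_W$ by a bounded number of line bundles $G$ on curves $\Et$, of bounded degree. It also filters $B/(I_W \cap B)$, with factors $U$ satisfying $U_n \subset H^0(\Et, G \otimes \calo(n))$. A suitable Veronese of $U$ is a finite module over the corresponding Veronese $R$ of $B/(I_E \cap B)$. The ring $R$ is a subring of the commutative ring $\bigoplus_n H^0(\Et,\calo(n))$, which is finite over it because $\Bt$ is finite over $B$. So $U$ defines a subsheaf of the direct image of $G$ on the curve $\Proj R$. Its constant term is the Euler characteristic of this subsheaf, which is at most $h^0(G) \leq c$.

Adding up and using proposition~\ref{pextend} gives $d_0 \leq \chi(J_W) + c$. Since $\chi(A) = \chi(J_W) + \sum \chi(G)$, the first claim follows.

If $Z^+ \neq Z$, then $C$ is smooth and has level $0$. At the general point which we blow up, the completion of $A$ is the order of $N \times N$ matrices whose entries below the diagonal vanish on $C$. Extend it to the order with entries in $\calo$ on and above the diagonal and in $\calo(-C^+)$ below, where $C^+$ is the strict transform. This has direct image $A$ and no higher direct image. \done

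From now on we write $Z$ for $Z^+$, and $A$ for this order on it.

\section{Elements of bounded height} \label{sheight}

Let $g \in D$. At the generic point of a curve $E \subset Z$, the left ideal $\{r \in A : rg \in A\}$ is principal, say with generator $r_E$. We define the {\em polar divisor} of $g$ by
$$P(g) = \sum_E \operatorname{ord}_E(\Nrd r_E)\,E .$$
The quotient of $A$ by this left ideal has cycle $NP(g)$.

\begin{prop} \label{pheight}
An element $g$ lies in $D^{\sharp}$ if and only if $P(g)$ is bounded.
\end{prop}
\pf Suppose $g = bb'^{-1}$ with $b,b' \in B_n$. Locally $b = ua^n$ and $b' = u'a^n$ with $u,u' \in A$. The map $r \mapsto ru$ embeds $A/Ar_E$ in $A/Au'$. So $P(g) \leq \dv(b')$, which is bounded if $n$ is.

Conversely, suppose $P = P(g)$ is bounded, and let $n$ be such that $B_n \cap gB_n = 0$. For $u \in B_n + gB_n$ we have $r_Eu \in Aa^n$ along each $E$. So $u \mapsto \Nrd(uz^{-n})$ defines a homogeneous polynomial map
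$$B_n \oplus gB_n \lm H^0(Z, \calo(\dv(z^n) + P)).$$
Only $0$ maps to $0$, as $D$ is a division ring. Hence $2\dim B_n \leq h^0(\dv(z^n) + P)$. This is the device of Artin and de Jong recorded in [CC, proposition~4.1].

Choose a bounded $j$ such that $P + j\Theta$ is ample and $K + j\Theta$ is effective. The latter is possible by Riemann-Roch, since the base of the ruling has bounded genus. Then $M = \dv(z^n) + P + j\Theta$ is ample. Kodaira vanishing holds on birationally ruled surfaces in every characteristic [Muk, theorem~3], so
$$2\dim B_n \leq h^0(K + M) = \chi(K+M) \leq \tfrac{1}{2}dn^2 + c(n+1),$$
with $c$ independent of $n$. This fails for some bounded $n$. For that $n$, there are non-zero $b,b' \in B_n$ with $b = gb'$. \done

\section{The generic fibre} \label{sgeneric}

By theorem~\ref{tanti}, equality holds in lemma~\ref{lfibre}. So $L = H^0(A_{\eta})$ is a field of degree $N$ over $k(S)$, and $H^1(A_{\eta}) = 0$. As in [CC], let $S'$ be the integral curve with $\calo_{S'} = f_*A$ and function field $L$. Since $R^1f_*A$ has finite length, $\chi(\calo_{S'}) \geq \chi(A)$. Theorem~\ref{tchi} therefore shows that $S'$ has bounded arithmetic genus.

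Fix a horizontal component $Y$ of $C$, so $Y \cdot F$ is $1$ or $2$. Let $\nu = \nu_Y$ and let $L' = k(\tilde{Y})$ be its residue field. Then $L$ embeds in $L'$ with index $Y \cdot F$. Let $L^{\sharp} \subset L$ and $L'^{\sharp} \subset L'$ consist of the functions of bounded degree on $S'$ and $\tilde{Y}$ respectively. Both curves have bounded genus, so there are non-constant functions of bounded degree, and any two satisfy a polynomial relation of bounded degree. Thus $L^{\sharp}$ and $L'^{\sharp}$ are function fields of curves over $k^{\sharp}$. Also $L \cap L'^{\sharp} = L^{\sharp}$ and $[L'^{\sharp}:L^{\sharp}] = [L':L]$.

For $j \geq 0$, put $V_j = H^0((J_{-jY})_{\eta})$. This is an $L$-bimodule. As $H^1(A_{\eta}) = 0$, its dimension over $L$ on either side is $1 + j\,Y \cdot F$.

\begin{lemma} \label{lresidue}
\begin{enumerate}
\item If $g \in D^{\sharp}$ and $\nu(g) = 0$, then the residue $\bar{g}$ lies in $L'^{\sharp}$.
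\item We have $L \cap D^{\sharp} = L^{\sharp}$.
\item There is an element $\xi \in V_1 \cap D^{\sharp}$ which is not in $L$.
\end{enumerate}
\end{lemma}
\pf In i), $P(g)$ does not contain $Y$. For $\theta \in k$, the function $\Nrd(\theta - g)$ has polar divisor at most $P(g)$. Its restriction to $Y$ is the norm of $\theta - \bar{g}$ from $\tilde{Y}$, which for general $\theta$ has $\deg \bar{g}$ poles. So $\deg \bar{g} \leq P(g) \cdot Y$. This proves i), and also $L \cap D^{\sharp} \subset L^{\sharp}$.

Choose a smooth point $o \in S'$. In the stalk of $f_*A$ at the image of $o$, let $\varpi$ be a generator of the ideal of $o$. Its reduced norm is its norm from $L$ to $k(S)$, which has a simple zero. So every $x \in H^0(\calo_{S'}(\ell o))$ has $P(x) \leq \ell F$, and lies in $D^{\sharp}$ if $\ell$ is bounded. By Riemann-Roch on $S'$, each element of $L^{\sharp}$ is a ratio of two such sections. This proves ii).

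The sheaf $\mathcal{V} = f_*J_{-Y}$ is a left $\calo_{S'}$-module of rank at least two. By lemma~\ref{lpieces} and theorem~\ref{tchi}, $\chi(\mathcal{V}) \geq \chi(J_{-Y}) \geq -c$. Hence $h^0(\mathcal{V}(\ell o)) > \ell + 1$ for some bounded $\ell$. As $\mathcal{V} \cap L = \calo_{S'}$, some section $\xi$ of $\mathcal{V}(\ell o)$ is not in $L$. It has $P(\xi) \leq \ell F + Y$. \done

\begin{lemma} \label{lgenerate}
Let $R$ be a subring of $D^{\sharp}$ which contains $L^{\sharp}$ and, for each bounded $j$, a left $L$-basis of $V_j$. Then $D^{\sharp}$ is the left quotient ring of $R$.
\end{lemma}
\pf We first show that elements of $D^{\sharp}$ which are left independent over $L^{\sharp}$ remain so over $L$. Replace them by a basis of their span which is adapted to the filtration by $\nu$. Take the members with a given valuation and divide them on the right by one of their number. The residues are independent over $L^{\sharp}$. They lie in $L'^{\sharp}$ by lemma~\ref{lresidue}, so they are independent over $L$. The claim follows, since $\nu$ is trivial on $L$.

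Now let $g \in D$. The left ideal $I = \{r \in A_{\eta} : rg \in A_{\eta}\}$ has colength $NP(g) \cdot F$ over $k(S)$. So for $j = P(g) \cdot F$, the sheaf $(J_{-jY})_{\eta}I$ has a non-zero section $r$. Both $r$ and $rg$ lie in $V_j$.

If $g \in D^{\sharp}$ then $j$ is bounded. Let $\{\xi_l\} \subset R$ be a basis of $V_j$. The elements $\xi_lg$ and $\xi_l$ together are dependent over $L$, hence over $L^{\sharp}$. The $\xi_l$ are independent, so such a relation has the form $r'g = r''$ with $r',r'' \in R$ and $r' \neq 0$. \done

\begin{thm} \label{tsection}
If $Y \cdot F = 1$, then $D^{\sharp}$ is of type ii) on Artin's list.
\end{thm}
\pf Here $L' = L$ and $V_1 = L \oplus L\xi$. So $\xi x = \s(x)\xi + \delta(x)$ for $x \in L$, where $\s$ is a $k$-automorphism and $\delta$ is a $\s$-derivation. Automorphisms preserve degree, so $\s$ preserves $L^{\sharp}$. For $x \in L^{\sharp}$ we then have $\delta(x) \in L \cap D^{\sharp} = L^{\sharp}$. The powers $1,\xi,\ldots,\xi^j$ have distinct valuations and form a basis of $V_j$. By lemma~\ref{lgenerate}, $D^{\sharp}$ is the quotient ring of $L^{\sharp}[\xi;\s,\delta]$. If $\s \neq 1$ on $L^{\sharp}$, then $\delta$ is inner and can be removed by a change of variable. \done

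When $Y$ is a bisection we obtain a ring of invariants. For division algebras on $\PP^2$ ramified on a smooth cubic, a description of this kind was given by Van den Bergh [VdB97]; compare also the dihedral construction of ruled surfaces in [Rains, \S2].

\begin{thm} \label{tbisection}
If $Y \cdot F = 2$, then $D^{\sharp}$ is of type ii) or iii) on Artin's list.
\end{thm}
\pf Extend scalars from $k(S)$ to its quadratic extension $k(Y)$. Let $\iota$ be the Galois involution and put $\Tr = 1 + \iota$. The only ramification point of $A_{\eta}$ splits into two, at each of which the completion is unchanged. So $D' = D \otimes_{k(S)} k(Y)$ is a division ring. The extended order is maximal, with radicals $J_1,J_2$ at the two points, and its ring of sections is $L \otimes k(Y) = L'$. On $L'$, the involution $\iota$ is the non-trivial automorphism $s$ over $L$.

The sheaf $J_1^{-1}J_2$ has Euler characteristic $N$, so it has a section $t \neq 0$. The divisor of $\Nrd t$ has degree zero, so $t$ generates this sheaf on either side. Hence $t$ normalises $L'$, say $tx = \s(x)t$. Also $\iota(t)$ generates $J_1J_2^{-1}$, so $\iota(t) = ut^{-1}$ with $u \in L'$. It follows that $s\s s = \s^{-1}$ and $s(u) = \s(u)$. Counting dimensions gives
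$$V_j = L \oplus \Tr(L't) \oplus \cdots \oplus \Tr(L't^j).$$
By the proof of lemma~\ref{lgenerate}, $L'$ and $t$ generate $D'$. So if $\s^m = 1$ then $t^m$ is central, and its valuation $-m$ is divisible by $N$. Thus $\s$ has infinite order on $L'^{\sharp}$. In particular it does not preserve $L^{\sharp}$, since otherwise it would commute with $s$ and have order at most two.

We may multiply $t$ by any non-zero element of $L'$, so we can assume $\xi - \Tr t \in L$. Choose $x \in L^{\sharp}$ with $\s(x) \notin L$. Then $\xi x - x\xi = \Tr((\s(x) - x)t)$ lies in $D^{\sharp}$. Rescaling $t$ again, we can assume $\Tr t \in D^{\sharp}$. Multiplying on both sides by $L^{\sharp}$, and using $L'^{\sharp} = L^{\sharp} + L^{\sharp}\s(x)$, we obtain $\Tr(L'^{\sharp}t) \subset D^{\sharp}$.

For $g,h \in L'^{\sharp}$ we have
$$\Tr(g\s(h)t)\Tr(t) - \Tr(gt)\Tr(ht) = \Tr\bigl(g\,\s((h - s(h))u)\bigr).$$
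The left side is in $D^{\sharp}$ and the right side is in $L$, so both are in $L^{\sharp}$. Fixing $h \notin L$ and letting $g$ run through a basis, we find that $u \in L'^{\sharp}$. So $\iota$ preserves the ring $L'^{\sharp}[t^{\pm 1};\s]$. Its fixed ring $R$ lies in $D^{\sharp}$, by induction on $j$ using
$$\Tr(gt^{j+1}) = \Tr(gt^j)\Tr(t) - \Tr(g\s^j(u)t^{j-1}).$$
By lemma~\ref{lgenerate}, $D^{\sharp}$ is the quotient ring of $R$. This quotient ring is the fixed ring $L'^{\sharp}(t;\s)^{\iota}$, because the left ideal of denominators of an invariant element is $\iota$-stable and so contains a non-zero invariant.

The element $u$ is fixed by the non-trivial involution $s' = \s^{-1}s$. Replacing $t$ by $ty$ multiplies $u$ by $ys'(y)$. The norm from $L'^{\sharp}$ to the fixed field of $s'$ is surjective by Tsen's theorem, so we may assume $\iota(t) = t^{-1}$.

As $\s$ has infinite order, the curve with function field $L'^{\sharp}$ has genus at most one. The relation $s\s s = \s^{-1}$ leaves three cases.
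\begin{itemize}
\item The curve is elliptic, $\s$ is a translation, and $s = -1$ for a suitable origin. By Van den Bergh's description of the Sklyanin division rings ([VdB96]; see also [A97], [VdB97]), the fixed ring is the function field of a Sklyanin algebra.
\item $L'^{\sharp} = k^{\sharp}(x)$ with $\s(x) = qx$ and $s(x) = x^{-1}$. The fixed ring is isomorphic to $k^{\sharp}(x)(t;\s)$ itself [SV, \S13.6].
\item $L'^{\sharp} = k^{\sharp}(x)$ with $\s(x) = x+1$ and $s(x) = -x$. The invariants $y = t + t^{-1}$ and $x' = (t - t^{-1})x$ satisfy $[x',y] = 4 - y^2$. They generate a division subring $k^{\sharp}(y)(x';\delta)$ of index two, which must be the fixed ring. \done
\end{itemize}

\section{Lifting Artin's conjecture} \label{sfinal}

It remains to deduce the theorems of section~\ref{sintro}. Veronese subalgebras of a non-commutative surface are noetherian and have the same function field. Since the Hilbert function and the period are fixed, we can pass to a Veronese subalgebra of fixed index so that the period is one and $B_1 \neq 0$.

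\vspace{2mm}\noindent
\textbf{Proof of theorem~\ref{torders}.} If there were no such $N_0$, there would be a sequence of counterexamples satisfying hypothesis~\ref{aseq}. This contradicts theorem~\ref{tanti}, since $K + \Delta \equiv K/N$ on $Z^+$. \done

\noindent
\textbf{Proof of theorem~\ref{tmain}.} List the non-zero elements of $R$ as $r_1,r_2,\ldots$. Choose a prime $\mathfrak{p}_i$ in the given dense set which does not contain $r_1 \cdots r_i$, and let $B^{[i]}$ be the fibre at $\mathfrak{p}_i$. Then $R$ embeds in $k^{\sharp}$, so the characteristic is zero or infinite. Since the $\BB_n$ are finitely generated projective, $B^{\sharp} = \BB \otimes_R k^{\sharp}$. The field $k^{\sharp}$ is algebraically closed with the cardinality of the continuum, and $R$ is countable. So $k^{\sharp} \simeq \CC$ over $R$. Thus $\BB \otimes_R \CC$ is a domain with function field $D^{\sharp}$.

If $N$ is bounded, then $D^{\sharp}$ satisfies a polynomial identity and is finite over its centre by Kaplansky's theorem. If $N$ is infinite, then hypothesis~\ref{aseq} holds and theorems~\ref{tsection} and \ref{tbisection} apply. \done

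\noindent
\textbf{Proof of theorem~\ref{tlift}.} Let $B$ be one of the given fibres, over $k = \Fp$. By theorem~\ref{tmain}, it suffices to show that $B$ satisfies a polynomial identity. Let $k(Z)$ be the centre of $D(B)$. Choose a finite dimensional subspace $V \subset k(Z)$ containing $1$ and a set of field generators. Choose a homogeneous $b \in B$ of positive degree with $0 \neq Vb \subset B$, and let $\tau$ be the automorphism of $k(Z)$ given by conjugation by $b$.

The subalgebra of $k(Z)[b;\tau]$ generated by $Vb$ lies in $B$, so it has GK dimension at most three. By Rogalski's computation of the GK dimension of such algebras [Rog, theorem~1.1 and \S\S3,7], $\tau$ is then an automorphism of some smooth projective model, and a power of $\tau$ acts trivially on numerical classes. The automorphisms preserving an ample class form an algebraic group, whose $\Fp$-points have finite order. So $\tau$ has finite order. By the Skolem-Noether theorem, a power of $b$ acts on $D(B)$ as an inner automorphism. Hence the graded quotient ring of $B$ is finite over its centre. \done

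\vspace{5mm}
\noindent\textbf{\large References}

\begin{itemize}
\item[{[A97]}] M. Artin, ``Some problems on three-dimensional graded domains'', in {\em Representation theory and algebraic geometry}, LMS Lecture Notes \textbf{238}, (1997), p.1-19
\item[{[AdJ]}] M. Artin, A. J. de Jong, ``Stable orders over surfaces'', manuscript
\item[{[AIM]}] J. Bell, C. Ingalls, M. Satriano (organisers), ``Noncommutative surfaces and Artin's conjecture'', announcement and summary of a workshop at the American Institute of Mathematics, (2019)
\item[{[AS]}] M. Artin, J. T. Stafford, ``Noncommutative graded domains with quadratic growth'', {\em Invent. Math.} \textbf{122}, (1995), p.231-76
\item[{[AVe]}] M. Artin, J.-L. Verdier, ``Reflexive modules over rational double points'', {\em Math. Ann.} \textbf{270}, (1985), p.79-82
\item[{[Bell]}] J. Bell, ``Filtered deformations of commutative algebras of Krull dimension two'', arXiv preprint, (2021)
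\item[{[CC]}] D. Chan, K. Chan, ``Rational curves and ruled orders on surfaces'', arXiv:1106.6086
\item[{[CI]}] D. Chan, C. Ingalls, ``The minimal model program for orders over surfaces'', {\em Invent. Math.} \textbf{161}, (2005), p.427-52
\item[{[CK05]}] D. Chan, R. Kulkarni, ``Numerically Calabi-Yau orders on surfaces'', {\em J. London Math. Soc.} \textbf{72}, (2005), p.571-84
\item[{[CN]}] D. Chan, A. Nyman, ``Non-commutative Mori contractions and $\PP^1$-bundles'', arXiv:0904.1717
\item[{[dJ]}] A. J. de Jong, ``The period-index problem for the Brauer group of an algebraic surface'', {\em Duke Math. J.} \textbf{123}, (2004), p.71-94
\item[{[Ing]}] C. Ingalls, ``Deformations of orders'', PhD thesis, MIT, (1997)
\item[{[Kato]}] K. Kato, ``Swan conductors for characters of degree one in the imperfect residue field case'', {\em Contemp. Math.} \textbf{83}, (1989), p.101-31
\item[{[MR]}] J. McConnell, J. Robson, ``Noncommutative noetherian rings'', Graduate Studies in Mathematics \textbf{30}, AMS, (2001)
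\item[{[Muk]}] S. Mukai, ``Counterexamples to Kodaira's vanishing and Yau's inequality in positive characteristics'', {\em Kyoto J. Math.} \textbf{53}, (2013), p.515-32
\item[{[Rains]}] E. Rains, ``The birational geometry of noncommutative surfaces'', arXiv:1907.11301
\item[{[Rei]}] I. Reiner, ``Maximal orders'', Academic Press, (1975)
\item[{[Rog]}] D. Rogalski, ``GK-dimension of birationally commutative surfaces'', {\em Trans. of the AMS} \textbf{361}, (2009), p.5921-45
\item[{[SV]}] J. T. Stafford, M. Van den Bergh, ``Noncommutative curves and noncommutative surfaces'', {\em Bull. of the AMS} \textbf{38}, (2001), p.171-216
\item[{[VdB96]}] M. Van den Bergh, ``A translation principle for the four-dimensional Sklyanin algebras'', {\em J. Algebra} \textbf{184}, (1996), p.435-90
\item[{[VdB97]}] M. Van den Bergh, ``Division algebras on $\PP^2$ of odd index, ramified along a smooth elliptic curve are cyclic'', {\em S\'emin. Congr.} \textbf{2}, (1997), p.43-53
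\end{itemize}

\end{document}
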